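\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{The fluid phase of hard spheres in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension $d$ we construct the fluid phase of the hard sphere model on a torus, up to packing density $(\frac12-o(1))\,d\log d\cdot 2^{-d}$. This is the dynamical threshold predicted by replica theory. Glauber dynamics mixes rapidly within the fluid, stays in it for superpolynomial time, and reaches it by annealing in polynomial time. The fluid obeys the Frisch--Percus equation of state. Our range of fugacities exceeds that of earlier mixing results by a factor $d^{(1/2-o(1))d}$, and the constant $\frac12$ is sharp. At the top of the range the fluid is only metastable, and as a consequence the dynamics mixes slowly from a worst-case start.
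\end{abstract}

\maketitle

\section{Introduction}

The \emph{hard sphere model} at fugacity $z>0$ on the torus $\T=(\R/L\Z)^d$, $L\ge10$, is the law $\mu$ of a Poisson process of intensity $z$ conditioned to have no two points at distance less than one. Volume $|\cdot|$ is normalized so that a ball of radius one has volume one. Put $V=|\T|$ and $n=2^dV$. A configuration $X$ is the set of centers of a packing of spheres of diameter one, with packing density $\#X/n$. In the normalization of Helmuth, Perkins and Petti~\cite{HPP}, the volume is $n$ and the fugacity is $\lambda=2^{-d}z$. For a set $\cA$ of configurations let
\[
Z(\cA)=\sum_{k\ge0}\frac{z^k}{k!}\,\bigl|\{x\in\T^k:\{x_1,\dots,x_k\}\in\cA\}\bigr|,
\]
so that $\mu(\cA)=Z(\cA)/Z(\Omega)$, where $\Omega$ is the set of all configurations.

A point is \emph{free} for $X$ if its distance from $X$ is at least one. The \emph{insertion measure} is
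\[
\beta_X(S)=z\,|\{y\in S: y\text{ is free for }X\}|.
\]
In \emph{Glauber dynamics} each center is deleted at rate one, and new centers appear with intensity $\beta_X$. This is the single-center dynamics of~\cite{HPP} run in continuous time. The \emph{exit rate} $\phi(\cA)$ is the mean rate of jumps out of $\cA$ under $\mu(\cdot\mid\cA)$. Started from this law, the dynamics leaves $\cA$ before time $t$ with probability at most $t\phi(\cA)$.

Physicists have a precise picture of this model as $d\to\infty$. Define $\rho=\rho(z)$ by
\begin{equation}\label{eq:rho}
\rho e^{\rho}=z.
\end{equation}
The fluid should have $\rho$ centers per unit volume and pressure $\rho+\rho^2/2$; this is the equation of state of Frisch and Percus~\cite{FP}. Ikeda and Zamponi~\cite{IZ} conjecture that dynamics which insert and delete spheres keep the fluid equilibrated until $\rho\sim\frac12d\log d$, that is, until $z=d^{(1/2+o(1))d}$. Such predictions set crystals aside~\cite{PZ}, so they describe a phase that may be only metastable. Rigorous mixing results have so far stopped at $z=(e/2+o(1))^{d/2}$~\cite{GJMPPS}.

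We construct the fluid throughout the predicted range. Let $\cS$ be the family of sets $B\cap B'$ and $B\setminus B'$, where $B,B'\subset\T$ are open balls of radius at most $3$. Call $X$ \emph{homogeneous} if
\[
\beta_X(S)\le(\rho+1)|S|+1\qquad\text{for all }S\in\cS.
\]
With $c_0=10^{-10}$, our hypothesis on the parameters is
\begin{equation}\label{eq:hyp}
\kappa(z):=\exp\Bigl(\frac{c_0\,d}{\max\{1,z^{2/d}\}}\Bigr)\ \ge\ \log^2(dL).
\end{equation}
For large $d$ this holds whenever $L\le \exp(\log^4d)$ and
\[
z\le z_d:=\bigl(10^{-11}d/\log\log d\bigr)^{d/2}.
\]
Note that $\rho(z_d)=(\frac12-o(1))d\log d$. If $z\le d^{(1/2-a)d}$ for a fixed $a>0$, then $L$ may be doubly exponential in a power of $d$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,d_0>0$ with the following property. Suppose that $d\ge d_0$ and that \eqref{eq:hyp} holds, and put $T=d\kappa(z)$. Then there is a set $\cF$ of homogeneous configurations, with $\mu(\cF)>0$, such that the following hold for $\nu=\mu(\cdot\mid\cF)$.
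\begin{enumerate}[\rm(i)]
\item \emph{Lifetime.} $\phi(\cF)\le e^{-cT}$.
\item \emph{Rapid mixing.} If $X_0$ has density $p$ with respect to $\nu$, then for all $t\le e^{cT}$,
\[
\|\mathrm{Law}(X_t)-\nu\|_{TV}\le\|p\|_{L^2(\nu)}\bigl(e^{-t/2}+e^{-cT}\bigr).
\]
\item \emph{Equation of state.}
\[
\Bigl|\frac{\E_\nu\#X}{V}-\rho\Bigr|\le d^{-8},\qquad
\Bigl|\frac{\log Z(\cF)}{V}-\rho-\frac{\rho^2}{2}\Bigr|\le d^{-8}.
\]
\item \emph{Sampling.} Start from the empty configuration. For $j=\lceil2n\log n\rceil,\dots,1,0$ in turn, run the dynamics at fugacity $ze^{-j/n}$ for time $20\log n$. The law of the output is within $1/n$ of $\nu$ in total variation, and the expected number of attempted moves is at most $n^4$.
\end{enumerate}
\end{theorem}

Under \eqref{eq:hyp} we have $e^{cT}=n^{\omega(1)}$ as $d\to\infty$, so the lifetime is superpolynomial. Part (iii) also bounds the infinite volume pressure $P(z)=\lim_{L\to\infty}V^{-1}\log Z(\Omega)$.

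\begin{cor}\label{cor:pressure}
For large $d$ and all $z\le z_d$ we have $P(z)\ge\rho+\rho^2/2-1/d$.
\end{cor}

The constant $\frac12$ cannot be increased.

\begin{theorem}\label{thm:sharp}
Let $d$ be large and $z\ge(4d\log^2d)^{d/2}$. Every set $\cA$ of homogeneous configurations with $\mu(\cA)>0$ has $\phi(\cA)\ge z^{-2}$.
\end{theorem}

The spectral gap of the dynamics is at most $\phi(\cF)/(1-\mu(\cF))$. Hence at each fugacity covered by Theorem~\ref{thm:main}, either $\nu$ is superpolynomially close to $\mu$, or the gap is superpolynomially small. The second alternative does occur.

\begin{theorem}\label{thm:slow}
There is an absolute constant $c>0$ such that the following hold for all large $d$ and all $d\le L\le\exp(d^c)$. Let $z_1=(10^4d/\log d)^{d/2}$.
\begin{enumerate}[\rm(i)]
\item Theorem~\ref{thm:main} applies at $z_1$, where the fluid has $(\frac12-o(1))d\log d$ centers per unit volume. However, $\mu(\cF)\le e^{-d^2V}$ and $\E_\mu\#X\ge d^{6/5}V$.
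\item At some fugacity $z_*\le z_1$ we have $0.4\le\mu(\cF)\le0.6$, and both $\cF$ and its complement have exit rate at most $\exp(-d^{1+c})$.
\end{enumerate}
At both fugacities the spectral gap of Glauber dynamics is at most $\exp(-d^{1+c})$.
\end{theorem}

For $L=d$ we have $n\le d^{2d}$, so the relaxation time is superpolynomial in $n$ and $z$.

The proof of Theorem~\ref{thm:main} has three ingredients.
\begin{enumerate}
\item If every unit ball receives insertions at rate close to $\rho$, the dynamics quickly makes $\beta_X$ pseudorandom. On such configurations a Bochner inequality holds far beyond its worst-case range (Section~\ref{sec:relax}).
\item A state that is almost stationary in time must be almost invariant under translations. This forces the local insertion rate to solve \eqref{eq:rho}, more accurately than was assumed in the first step (Section~\ref{sec:space}).
\item Together these steps show that a Dirichlet problem for the dynamics has no eigenvalues in $(e^{-cT},\frac12)$. The number of eigenvalues below this interval cannot change as $z$ varies, and for tiny $z$ it is one (Section~\ref{sec:new}).
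\end{enumerate}
Theorems~\ref{thm:sharp} and~\ref{thm:slow} are proved in Section~\ref{sec:end}.

\subsection{Previous results}

The cluster expansion controls the model for $z\le1/e$. Helmuth, Perkins and Petti~\cite{HPP} used path coupling to prove rapid mixing and uniqueness of the Gibbs measure for $z<2$, and Michelen and Perkins~\cite{MP} extended uniqueness to $z<e$. The strongest earlier result is that of G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJMPPS}. They prove uniqueness, analyticity and rapid mixing for $z<(e/2+o(1))^{d/2}$, where $\rho=\Theta(d)$. They build on a spectral gap estimate of Kondratiev, Kuna and Ohlerich~\cite{KKO}, which comes from a Bochner identity; see also~\cite{BCDP}. We use the same identity, and the same fact about the Fourier transform of a ball.

Those results concern $\mu$ itself, in arbitrarily large volumes and from arbitrary initial states. Ours concern $\mu(\cdot\mid\cF)$, a metastable state in the spirit of Penrose and Lebowitz~\cite{PL}. Theorem~\ref{thm:slow} shows that the conditioning cannot be dropped. Dropping it from (iii) just for all $z=e^{O(d)}$ would already imply that the best packings have density $2^{-d+o(d)}$. Indeed, an exponentially denser packing, slightly dilated, would make the pressure exponentially large at such a fugacity.

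Jenssen, Joos and Perkins~\cite{JJP} proved the bound of Corollary~\ref{cor:pressure}, to leading order, for exponential fugacities up to $(4/3)^{d/2}$. Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} used a nibble, based on the smallness of codegrees, to build amorphous packings of density $(\frac12-o(1))d\log d\cdot2^{-d}$. Theorem~\ref{thm:main} shows that simulated annealing attains the same density, and identifies the law of its output. For independent sets in random regular graphs, Galanis and Zhang~\cite{GZ} recently reached the analogous density with a different kind of sampler. Klartag~\cite{Kl} constructed lattice packings of density $cd^22^{-d}$ by deforming a random lattice randomly. The crystal behind Theorem~\ref{thm:slow} is built from his idea.

Two further ideas come from the analysis of Markov chains. One is that a burn-in period produces local uniformity~\cite{DF}. The other is that annealing converts estimates on typical configurations into a sampler~\cite{HV,HMRW}.

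\subsection{Future directions}

We do not prove that infinite volume Gibbs measures are non-unique in any dimension, nor do we enlarge the range in which they are known to be unique. Non-uniqueness is known in the hyperbolic plane~\cite{BMP}. One obstacle to deducing it from Theorem~\ref{thm:slow}(ii) is that we cannot describe the complement of $\cF$, which might consist of fluid with bounded dense droplets in it.

Theorem~\ref{thm:main} shows that the dynamics does not arrest below the density conjectured in~\cite{IZ}, and Theorem~\ref{thm:sharp} shows that the homogeneous fluid ends there. What the dynamics does afterwards remains open. It would also be interesting to know whether annealing can be replaced by a single run at the target fugacity.

\section{Phases and their spectra}

Here we introduce the sets of configurations that we work with, and reduce Theorem~\ref{thm:main} to a statement about eigenvalues.

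\subsection{The Dirichlet form}

Write $B_s(x)$ for the open ball of radius $s$ about $x$, and $B(x)=B_1(x)$. For $x$ free let $D_xf(X)=f(X\cup x)-f(X)$. The generator of the dynamics is the bounded operator
\[
\cL f(X)=\int D_xf(X)\,\beta_X(dx)+\sum_{x\in X}\bigl(f(X\setminus x)-f(X)\bigr).
\]
The definition of $\mu$ gives the Georgii--Nguyen--Zessin identity
\begin{equation}\label{eq:gnz}
\E_\mu\sum_{x\in X}\theta(x,X\setminus x)=\E_\mu\int\theta(x,X)\,\beta_X(dx).
\end{equation}
It follows that $\cL$ is self-adjoint on $L^2(\mu)$, with $\cE(f,g):=-\langle f,\cL g\rangle=\E_\mu\int D_xfD_xg\,\beta_X(dx)$, and
\begin{equation}\label{eq:form}
\cE(f):=\cE(f,f)=\E_\mu\sum_{x\in X}\bigl(f(X)-f(X\setminus x)\bigr)^2.
\end{equation}
Let $\Phi(g)=\E_\mu\int|D_x(g^2)|\,\beta_X(dx)$. If $|\theta|\le1$, then \eqref{eq:gnz} holds for the measure $g^2\mu$ with an error of at most $\Phi(g)$. For $u_\cA=\1_\cA/\mu(\cA)^{1/2}$ we have $\phi(\cA)=\cE(u_\cA)=\Phi(u_\cA)$.

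\subsection{Good configurations}

Until the end of Section~\ref{sec:space} we fix a fugacity $\bar z$ satisfying \eqref{eq:hyp}, put $\kappa=\kappa(\bar z)$ and $T=d\kappa$, and consider fugacities $z\le\bar z$. Then
\[
z\le d^{d/2}\le V,\qquad \rho+1\le d\log d,\qquad \log^2d\le\kappa\le e^{c_0d},\qquad\log n\le d\sqrt\kappa=o(T).
\]
A quantity is \emph{negligible} if it is at most $e^{-cT}$ for an absolute constant $c>0$ once $d$ is large. We write $\delta$ for a negligible quantity, which may change from line to line. Thus $n^{O(1)}\delta$, $T\delta$ and $\sqrt\delta$ are negligible.

The total jump rate is at most $zV+n\le n^2$. Hence $\|\cL\|\le2n^2$, and by Cauchy--Schwarz
\begin{equation}\label{eq:flux}
\Phi(g)\le2n\,\cE(g)^{1/2}\|g\|.
\end{equation}
In particular, if $\|f\|\le1$, a negligible change to $f$ changes $\cE(f)$ and $\|\cL f\|$ negligibly.

Set
\[
\eps=d^{-10},\qquad r=10^{-4},\qquad\omega=10^{-d}.
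\]
Let $\cU$ and $\cU^*$ be the sets of configurations $X$ such that, for all $S\in\cS$ and $Y\subseteq X$,
\begin{align*}
\cU:&\qquad\beta_Y(S)\le(\rho+2d^{-8})|S|+2\omega&&\text{whenever }\#(X\setminus Y)\le1,\\
\cU^*:&\qquad\beta_Y(S)\le(\rho+d^{-8})|S|+\omega&&\text{whenever }\#(X\setminus Y)\le2.
\end{align*}
The \emph{local insertion rate} at $y\in\T$ is
\[
h_X(y)=\beta_{X\setminus B_r(y)}\bigl(B(y)\bigr).
\]
At most one center is removed here; it is removed because it could cover most of $B(y)$. For $1\le j\le9$ define
\[
\cG_j=\{X\in\cU:|h_X(y)-\rho|\le j\eps\text{ for all }y\},\qquad\cG_j^*=\cG_j\cap\cU^*.
\]
These sets are translation invariant and consist of homogeneous configurations.

We have $\beta_X(B(y))\le h_X(y)$, with equality outside a set of $y$ of volume at most $nr^d$. Integrating over $y$ gives
\begin{equation}\label{eq:avg}
\bigl(1-(2r)^d\bigr)\inf h_X\le\beta_X(\T)/V\le\sup h_X.
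\end{equation}

\subsection{New results}\label{sec:new}

The $k$th Dirichlet eigenvalue of $\cA\subseteq\Omega$ is
\[
E_k(\cA)=\inf_W\ \sup_{0\ne f\in W}\cE(f)/\|f\|^2,
\]
where $W$ ranges over $k$-dimensional subspaces of $L^2(\mu)$ consisting of functions supported on $\cA$. Sections~\ref{sec:relax} and~\ref{sec:space} prove the following self-improvement property.

\begin{theorem}\label{thm:window}
Let $z\le\bar z$ and $k\ge1$. If $E_k(\cG_2)<\frac12$, then $E_k(\cG_1^*)\le\delta$.
\end{theorem}

Varying the fugacity then determines the bottom of the spectrum.

\begin{theorem}\label{thm:spec}
For all $z\le\bar z$ we have $E_1(\cG_1^*)\le\delta$ and $E_2(\cG_2)\ge\frac12$.
\end{theorem}

\begin{proof}
Call $z,z'\le\bar z$ \emph{close} if $|\log(z'/z)|\le1/n$. Passing from $z$ to $z'$ multiplies every insertion measure by $z'/z$ and changes $\rho$ by at most $1/n$. Hence $\cG_1^*(z)\subseteq\cG_2(z')$. Since $\#X\le n$, formula \eqref{eq:form} shows that each quotient $\cE(f)/\|f\|^2$ changes by a factor of at most $e$. By Theorem~\ref{thm:window}, if $E_k(\cG_2)<\frac12$ holds at $z$, then it holds at $z'$. So for each $k$ it holds either for all $z\le\bar z$ or for none.

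If $z\le100^{-d}$, the trivial bound $\beta_Y(S)\le z|S|$ gives $\cG_1^*=\Omega$, so $E_1(\cG_2)=0$. By Lemma~\ref{lem:bochner} below, $-\cL$ then has no spectrum in $(0,1-1/d)$. Its kernel consists of the constants, because $\cE(f)=0$ forces $f=f(\emptyset)$ almost everywhere. Thus $E_2(\cG_2)\ge\frac12$. Therefore $E_1(\cG_2)<\frac12\le E_2(\cG_2)$ for all $z\le\bar z$, and Theorem~\ref{thm:window} gives $E_1(\cG^*_1)\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct a set $\cF_z$ for every $z\le\bar z$, and write $\nu_z$ for the conditioned measure.

(i) For $z\le100^{-d}$ take $\cF_z=\Omega$. Otherwise choose $g$ supported on $\cG_1^*$ with $\|g\|=1$ and $\cE(g)\le\delta$. By \eqref{eq:flux},
\[
\int_0^\infty\cE(\1_{\{g^2>s\}})\,ds=\Phi(g)\le\delta=\delta\int_0^\infty\mu(g^2>s)\,ds.
\]
So some level set $\cF_z=\{g^2>s\}\subseteq\cG_1^*$ has positive measure and negligible exit rate.

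(ii) Let $H_2=-\1_{\cG_2}\cL\1_{\cG_2}$, acting on functions supported on $\cG_2$. By Theorem~\ref{thm:spec} and the min-max principle, its spectrum below $\frac12$ is a single simple eigenvalue. Let $\varphi$ be a unit eigenfunction. Since $\cE(|\varphi|)\le\cE(\varphi)$, we may take $\varphi\ge0$. For $\cA\subseteq\cG_2$ of positive measure we have $1-\langle u_\cA,\varphi\rangle^2\le2\phi(\cA)$, and hence
\begin{equation}\label{eq:ground}
\|u_\cA-\varphi\|^2\le4\phi(\cA).
\end{equation}
Put $u=u_{\cF_z}$, $f=pu$ and $M=\|f\|=\|p\|_{L^2(\nu)}\ge1$. The function $f-u$ has norm at most $M$ and is orthogonal to $u$. By \eqref{eq:ground}, $|\langle f-u,\varphi\rangle|\le M\delta$. The spectral theorem now gives
\[
\|e^{-tH_2}f-u\|\le\|e^{-tH_2}(f-u)\|+\|e^{-tH_2}u-u\|\le M(e^{-t/2}+\delta)+\sqrt{t\phi(\cF_z)}.
\]
The semigroup $e^{-tH_2}$ describes the dynamics killed on leaving $\cG_2$. So the density of $X_t$ with respect to $\mu$ is at least $u\,e^{-tH_2}f$, while that of $\nu$ is $u^2$. The total variation distance is therefore at most $\|e^{-tH_2}f-u\|$. This proves (ii) if $c$ is small enough.

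(iii) Suppose that $\cA\subseteq\cG_2$ has negligible exit rate. Applying the approximate form of \eqref{eq:gnz} with $\theta=1$, and then \eqref{eq:avg}, gives
\begin{equation}\label{eq:dens}
\bigl|\E_\mu[\#X\mid\cA]/V-\rho\bigr|\le3\eps.
\end{equation}
This proves the first estimate. Moreover \eqref{eq:ground} gives $\langle u_\cA,u_{\cF_z}\rangle\ge1-\delta$, so
\begin{equation}\label{eq:unique}
\mu(\cA\triangle\cF_z)\le\delta\,\mu(\cF_z).
\end{equation}
If $z,z'$ are close, then $\cF_z$ is such a set $\cA$ at every fugacity between them. The derivative of $\log Z(\cA)$ with respect to $\log z$ is $\E_\mu[\#X\mid\cA]$, and that of $\rho+\rho^2/2$ is $\rho$. By \eqref{eq:dens} and \eqref{eq:unique}, the quantity
\[
V^{-1}\log Z(\cF_z)-\rho-\rho^2/2
\]
changes by at most $3\eps|\log(z'/z)|+\delta$ between $z$ and $z'$. For $z\le100^{-d}$ it is $O(100^{-d})$. Summing over $O(nd\log d)$ steps bounds it by $O(\eps d\log d)\le d^{-8}$.

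(iv) The first fugacity is at most $1/V\le100^{-d}$. There $\nu=\mu$ and $\mu(\{\emptyset\})\ge1/e$, so (ii) applies with $\|p\|_{L^2(\nu)}\le3$. If $z,z'$ are consecutive fugacities, then by \eqref{eq:unique} the law $\nu_z$ is within $\delta$ of a law with density at most $3$ with respect to $\nu_{z'}$. By (ii), each stage adds at most $3n^{-10}+\delta$ to the error. There are $O(n\log n)$ stages, and moves are attempted at rate at most $n^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pressure}]
Take $L=d^5$. A configuration on $\T$ is also a configuration in the cube $[0,L)^d$. Placing such cubes with period $L+1$ gives $P(z)\ge(1+1/L)^{-d}V^{-1}\log Z(\cF)$. Now use Theorem~\ref{thm:main}(iii).
\end{proof}

\subsection{Notation and conventions}

The dimension is always assumed to be large, and implicit constants are absolute. Norms of functions on $\Omega$, and of operators acting on them, are taken in $L^2(\mu)$. The sets $\cG_j$ and $\cG_j^*$ are universally measurable, which is all we need. We fix a $d^{-13}$-net $\cN\subset\T$ with $n^{O(1)}$ points.

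Two standard bounds for $|x-y|=s$ are
\begin{equation}\label{eq:lens}
|B(x)\cap B(y)|\le e^{-ds^2/8},\qquad|B(x)\setminus B(y)|\le s\sqrt d.
\end{equation}
Put $\gamma(s)=(\rho+1)e^{-ds^2/8}+2\omega$ and $\eta=\gamma(r)$, so that $\eta\le e^{-10c_0d}$. If $X\in\cU$ and $Y\subseteq X$ omits at most one center, then
\begin{equation}\label{eq:codeg}
\beta_Y\bigl(B(x)\cap B(y)\bigr)\le\gamma(s)\qquad\text{whenever }|x-y|\ge s.
\end{equation}

\section{Relaxation on good configurations}\label{sec:relax}

Let $\sigma$ be the exit time from $\cG_9$. On functions supported on $\cG_9$, define $H=-\1_{\cG_9}\cL\1_{\cG_9}$ and $Q_t=e^{-tH}$. Then $Q_t$ is self-adjoint, and $Q_tf(X)=\E_X[f(X_t);\sigma>t]$. This section proves the following.

\begin{theorem}\label{thm:relax}
Let $f$ be supported on $\cG_j$, where $j\le7$, and let $\|f\|=1$. For $d\le t\le T$,
\begin{align}
\|Q_tf-\1_{\cG_{j+1}^*}Q_tf\|&\le\delta,\label{eq:loc}\\
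\cE(Q_tf)&\le e^{-3(t-d)/2}+\delta.\label{eq:decay}
\end{align}
\end{theorem}

\subsection{Deterministic estimates}

\begin{lemma}\label{lem:lip}
Let $X\in\cU$ and $y\in\T$.
\begin{enumerate}[\rm(a)]
\item If $\mathrm{dist}(y,X)\ge s$, then $\beta_X(B(y))\ge h_X(y)-\gamma(s)$.
\item For every free $x$ we have $|h_{X\cup x}(y)-h_X(y)|\le\eta$. Moreover,
\[
\int|h_{X\cup x}(y)-h_X(y)|\,\beta_X(dx)\le(\rho+1)^2.
\]
\item If $|y-y'|\le d^{-13}$, then $|h_X(y)-h_X(y')|\le\eps/10$.
\item One insertion or deletion takes any configuration in $\cG_8^*$ into $\cG_9$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=X\setminus B_r(y)$. In (a), the difference $h_X(y)-\beta_X(B(y))$ is either zero or equal to $\beta_Y(B(x)\cap B(y))$, where $x$ is the removed center. Apply \eqref{eq:codeg}.

In (b) the difference is zero if $|x-y|<r$. Otherwise its absolute value is $\beta_Y(B(x)\cap B(y))\le\eta$. The integral is at most $\int_{B(y)}\beta_X(B(v))\,\beta_Y(dv)\le(\rho+1)^2$.

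For (c) let $Y'=X\setminus B_{2r}(y)$, which omits at most one center. By \eqref{eq:codeg}, $|h_X(v)-\beta_{Y'}(B(v))|\le\eta$ for $v=y,y'$. By \eqref{eq:lens} and the definition of $\cU$,
\[
|\beta_{Y'}(B(y))-\beta_{Y'}(B(y'))|\le(\rho+1)d^{-12}+2\omega.
\]

For (d), insertion preserves $\cU^*$ and deletion takes $\cU^*$ into $\cU$. Apply (b) to the smaller of the two configurations.
\end{proof}

On $L^2(\beta_X)$ define $K_Xg(x)=\int_{B(x)}g\,d\beta_X$. The next lemma says that for good $X$ this operator is almost positive semidefinite, however large $z$ is.

\begin{lemma}\label{lem:psd}
If $X\in\cG_9$, then $K_X\succeq-1/d$.
\end{lemma}

\begin{proof}
Write $\beta=\beta_X$, $a(x,y)=\1_{|x-y|<1}$ and $\bar\rho=\rho+3d^{-8}$. Then $\beta(B(y))\le\bar\rho$ for all $y$. Let $a_2,a_3$ be the iterates of the kernel $a$ with respect to volume, and let $k_2,k_3$ be its iterates with respect to $\beta$. Since $X\in\cU$, we have $k_2\le\bar\rho a_2+2\omega$. Using this twice,
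\[
k_3(x,y)\le\bar\rho\int a(x,v)k_2(v,y)\,dv+2\omega\bar\rho\le\bar\rho^2a_3(x,y)+4\omega\bar\rho.
\]
Put $b(x,y)=4\omega\bar\rho\,\1_{|x-y|<3}$. The symmetric kernel $R=\bar\rho^2a_3+b-k_3$ is then nonnegative.

At every free point $x$ we have $\beta(B(x))=h_X(x)\ge\rho-9\eps$. So for free $x$,
\[
\int k_3(x,y)\,\beta(dy)\ge(\rho-9\eps)_+^3,\qquad\int a_3(x,y)\,\beta(dy)\le\bar\rho,\qquad\int b(x,y)\,\beta(dy)\le2^{-d}.
\]
Hence $\int R(x,y)\,\beta(dy)\le12\bar\rho^2d^{-8}+2^{-d}\le d^{-5}$. By Schur's test, $R$ and $b$ both have norm at most $d^{-5}$ on $L^2(\beta)$.

Let $g$ be a unit vector in $L^2(\beta)$, and put $G(v)=\int_{B(v)}g\,d\beta$ for $v\in\T$. Cauchy--Schwarz gives $\int G(v)^2dv\le\bar\rho$. By the previous paragraph,
\[
\langle g,K_X^3g\rangle_\beta\ge\bar\rho^2\iint a(v,w)G(v)G(w)\,dv\,dw-2d^{-5}.
\]
Convolution with $a$ on $\T$ has eigenvalues of the form $\Gamma(\frac d2+1)(2/\xi)^{d/2}J_{d/2}(\xi)$ with $\xi\ge0$. The Bessel function $J_{d/2}$ is positive on $(0,d/2]$ and bounded by one in absolute value~\cite{Wa}. So these eigenvalues are at least $-\Gamma(\frac d2+1)(4/d)^{d/2}\ge-0.9^d$. It follows that $K_X^3\succeq-d^{-3}$.
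\end{proof}

\begin{lemma}\label{lem:bochner}
If $f$ is supported on $\cG_8^*$, then $Hf=-\cL f$ and $\|\cL f\|^2\ge(1-1/d)\cE(f)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lip}(d), $\cL f(X)$ and $D_xf(X)$ vanish unless $X\in\cG_9$. This gives the first claim. The second uses the Bochner computation of~\cite{BCDP,KKO}. Let $\cL^x$ be the generator with insertions in $B(x)$ suppressed. It is reversible for $\mu$ restricted to the event that $x$ is free. For $x$ free, the definition of $\cL$ gives
\[
-D_x\cL f=-\cL^xD_xf+D_xf+\int_{B(x)}D_yf\,\beta_X(dy).
\]
Multiply by $D_xf$ and integrate against $\beta_X(dx)\,\mu(dX)$. The left side gives $\|\cL f\|^2$. The first term on the right gives an integral over $x$ of Dirichlet forms, which is nonnegative. The second gives $\cE(f)$. By Lemma~\ref{lem:psd}, the third gives at least $-\cE(f)/d$.
\end{proof}

\subsection{Burn-in}

If $\Pr_X(\sigma>t,\,X_t\in\cB)\le\theta$ for all $X$, then $(Q_t\1_\cB f)^2\le\theta\,Q_t(f^2)$ by Cauchy--Schwarz. Therefore
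\begin{equation}\label{eq:op}
\|\1_\cB Q_t\|=\|Q_t\1_\cB\|\le\sqrt\theta.
\end{equation}
We will apply this first to the complement of $\cU^*$.

\begin{lemma}\label{lem:burn}
For all $X_0\in\cG_9$ and $t\ge d$ we have $\Pr(\sigma>t,\,X_t\notin\cU^*)\le\delta$.
\end{lemma}

\begin{proof}
By the Markov property we may take $t=d$. Construct the dynamics from a Poisson process of attempted insertions. Each attempt carries an independent exponential lifetime, which is revealed when the attempt is made. Let $\Xi=\bigcup_{t\le d}X_t$.

A ball of radius $6$ holds at most $13^d$ centers at any time, so deletions occur in it at rate at most $13^d$. By a Poisson tail bound and a union bound over $\cN$, with probability $1-\delta$ every ball of radius $5$ contains at most $14^d$ points of $\Xi$. Let $\mathsf E$ be the event that this holds and $\sigma>d$. Let $\beta^*(S)$ be the maximum of $\beta_Y(S)$ over sets $Y\subseteq X_d$ that omit at most two centers.

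\emph{Step 1: a moment bound.} Fix $s\le r$, an integer $k\le2^d$, and points $y_1,\dots,y_k$ at mutual distances at least $s$. Put $U=\bigcup_iB(y_i)$. Let $N$ count the centers that are inserted in $U$ and are still present at time $d$. These insertions form a counting process whose compensator at time $d$ is
\[
\Lambda=\int_0^de^{-(d-t)}\beta_{X_t}(U)\,dt.
\]
The exponential martingale gives $\E[q^Ne^{(1-q)\Lambda}]=1$ for $0<q\le1$.

Suppose that $\sigma>d$ and that each $y_i$ is at distance at least $s$ from $\Xi$. Lemma~\ref{lem:lip}(a), the bound \eqref{eq:codeg} and Bonferroni's inequality give $\beta_{X_t}(U)\ge k(\rho-9\eps-k\gamma(s))$ for all $t\le d$. Hence $\Lambda\ge m:=k(\rho-10\eps-k\gamma(s))$. Taking $q=1/(1+k\rho)$ gives
\[
\Pr(N\le2,\ \Lambda\ge m)\le e(1+k\rho)^2e^{-m}.
\]

Now fix a set $S$ contained in a ball of radius $4$. Consider the tuples in $S^k$ whose points are at distance at least $s$ from each other and from $\Xi$, and for which $\#(X_d\cap U)\le2$. Let $I$ be $z^k$ times the volume of this set of tuples. Since $ze^{-\rho}=\rho$,
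\[
\E[I;\sigma>d]\le e(1+k\rho)^2\bigl(\rho|S|e^{10\eps+k\gamma(s)}\bigr)^k.
\]
Suppose that $\mathsf E$ occurs and that $\beta^*(B_s(x))\le w$ for all $x$. Take $Y$ attaining $\beta^*(S)$, and choose $y_1,\dots,y_k$ one at a time among the points of $S$ that are free for $Y$. Each choice must avoid at most $14^d+k\le15^d$ balls of radius $s$. So $I\ge(\beta^*(S)-15^dw)_+^k$. By Markov's inequality, for any $u>1$ these two suppositions imply
\begin{equation}\label{eq:moment}
\beta^*(S)\le u\rho|S|e^{10\eps+k\gamma(s)}+15^dw,
\end{equation}
outside an event of probability at most $e(1+k\rho)^2u^{-k}$.

\emph{Step 2: small balls.} Take
\[
s=4\sqrt{(\log\kappa)/d},\qquad k=\lceil\kappa\rceil,\qquad u=e^d.
\]
The definition of $\kappa$ gives $zs^d\le(4\cdot10^{-5})^d$, so we may take this last number as $w$. Also $\gamma(s)=(\rho+1)\kappa^{-2}+2\omega$, so $k\gamma(s)\le d$. Apply \eqref{eq:moment} to $S=B_{2r}(x)$ for each $x\in\cN$. Since $u^{-k}\le e^{-T}$, on $\mathsf E$ and outside a negligible event we obtain
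\[
\sup_x\beta^*(B_r(x))\le\rho e^{2d+1}(2r)^d+(6\cdot10^{-4})^d\le0.002^d.
\]

\emph{Step 3: all of $\cS$.} Take
\[
s=r,\qquad w=0.002^d,\qquad k=\lceil d^{13}\kappa\rceil,\qquad u=e^\eps.
\]
Then $k\gamma(s)\le\eps$ and $u^{-k}\le e^{-d^2T}$. Round centers and radii to precision $100^{-d}$. This gives a family of $n^{O(1)}e^{O(d^2)}$ sets such that every $S\in\cS$ lies in a member of volume at most $|S|+20^{-d}$. Apply \eqref{eq:moment} to each member. On $\mathsf E$ and outside a negligible event, every $S\in\cS$ then satisfies
\[
\beta^*(S)\le\rho e^{12\eps}(|S|+20^{-d})+0.03^d\le(\rho+d^{-8})|S|+\omega.
\]
That is, $X_d\in\cU^*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relax}}

We first show that the local insertion rate moves slowly, in the sense of $L^2$. The method is that of Davies~\cite{Da}.

\begin{lemma}\label{lem:davies}
Let $y\in\T$ and $\cA,\cB\subseteq\cG_9$. Suppose that $h_X(y)\ge h_{X'}(y)+\eps/4$ for all $X\in\cA$ and $X'\in\cB$. Then $\|\1_\cA Q_t\1_\cB\|=\|\1_\cB Q_t\1_\cA\|\le\delta$ for all $t\le T$.
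\end{lemma}

\begin{proof}
Put $\psi(X)=(T/\eps)h_X(y)$ and $g=e^\psi Q_tf$. By Lemma~\ref{lem:lip}(b), $|D_x\psi|\le T\eta/\eps\le1$ on $\cG_9$. With $\chi=2\cosh(D_x\psi)-2$,
\[
D_x(e^\psi g)\,D_x(e^{-\psi}g)=(D_xg)^2-\chi g\,(g+D_xg)\ge-(\chi+\chi^2/4)g^2\ge-2(D_x\psi)^2g^2.
\]
Using Lemma~\ref{lem:lip}(b) again,
\[
\frac{d}{dt}\|g\|^2=-2\cE(e^\psi g,e^{-\psi}g)\le4(T/\eps)^2\eta(\rho+1)^2\|g\|^2\le\|g\|^2/T.
\]
So $\|e^\psi Q_tf\|\le2\|e^\psi f\|$ for $t\le T$. If $f$ is supported on $\cB$, this gives $\|\1_\cA Q_tf\|\le2e^{-T/4}\|f\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
If $X\in\cG_9\setminus\cG_{j+1}$, then by Lemma~\ref{lem:lip}(c) some $y\in\cN$ has $|h_X(y)-\rho|\ge(j+0.9)\eps$. Apply Lemma~\ref{lem:davies} for each $y\in\cN$ and each sign. This shows that $Q_tf$ has negligible norm outside $\cG_{j+1}$. By Lemma~\ref{lem:burn} and \eqref{eq:op}, it also has negligible norm outside $\cU^*$. This proves \eqref{eq:loc}.

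Next apply Lemma~\ref{lem:bochner} to $\1_{\cG_{j+1}^*}Q_tf$, and use \eqref{eq:loc}. For $d\le t\le T$ we obtain
\[
\frac{d}{dt}\cE(Q_tf)=-2\|HQ_tf\|^2\le-\tfrac32\cE(Q_tf)+\delta.
\]
The spectral theorem gives $\cE(Q_df)\le1$, and \eqref{eq:decay} follows.
\end{proof}

\section{From temporal to spatial invariance}\label{sec:space}

Theorem~\ref{thm:relax} loses accuracy: it passes from $\cG_j$ to $\cG_{j+1}$. In this section we recover the loss, using the translation symmetry of the torus.

\subsection{Translation invariance}

For $v\in\R^d$ let $\tau_vg(X)=g(\{x+v:x\in X\})$.

\begin{lemma}\label{lem:trans}
Let $f$ be supported on $\cG_7$ with $\|f\|=1$, and put $g=Q_Tf$. Then $\|g-\tau_vg\|\le\delta$ for all $v$.
\end{lemma}

\begin{proof}
Let $0<\zeta<1/d$. Join two centers by an edge if their distance is less than $1+\zeta$, and call a center \emph{tight} if it lies on an edge. Let $\cB$ be the translation invariant set of configurations with at least five tight centers. Each of these contains a forest with three edges.

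With probability at least $1-ne^{-T}$, no initial center survives until time $T$. In that case $X_T$ is contained in the set of attempted insertions whose lifetimes extend past $T$. This set is a Poisson process of intensity at most $z$. The expected number of its three-edge forests with all edge lengths in $[1,1+\zeta)$ is at most $n^{O(1)}\zeta^3$. By \eqref{eq:op},
\begin{equation}\label{eq:tight}
\|\1_\cB g\|\le n^{O(1)}\bigl(e^{-T/2}+\zeta^{3/2}\bigr).
\end{equation}

Suppose that $|v|\le\zeta$ and $X\notin\cB$. Label the centers of $X$ uniformly at random. We translate them by $v$ one at a time. Each component of the graph has at most four vertices, so it lifts to $\R^d$. Move the tight centers first, in decreasing order of $\langle x,v\rangle$ in these lifts. Then move the other centers in the order of their labels.

Every intermediate set $X^i$ is a valid configuration. Indeed, a pair at distance at least $1+\zeta$ cannot come closer than $1$. If $x,x'$ form an edge and $x$ moves first, then $\langle x-x',v\rangle\ge0$, so $|x+v-x'|\ge|x-x'|$.

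The order of the moves is determined by the ordered list of labels of the tight centers. There are at most $(n+1)^4$ such lists. For a fixed list and a fixed $i$, the map $X\mapsto X^i$ acts on labeled $k$-tuples as a translation of $\T^k$, and so preserves volume. Let $Y$ be $X^i$ with its most recently moved center deleted. Then
\[
|g(X^{i-1})-g(X^i)|\le|g(X^{i-1})-g(Y)|+|g(X^i)-g(Y)|.
\]
On the set of labeled configurations with the given list, each term on the right has $L^2$ norm at most $\cE(g)^{1/2}$, by \eqref{eq:form}. Summing over lists and over $i\le n$ gives
\[
\|g-\tau_vg\|\le2\|\1_\cB g\|+n^{O(1)}\cE(g)^{1/2}.
\]

Any translation of $\T$ is a composition of at most $n/\zeta$ translations of length at most $\zeta$. By \eqref{eq:tight}, for all $v$,
\[
\|g-\tau_vg\|\le n^{O(1)}\Bigl(\zeta^{1/2}+\frac{e^{-T/2}+\cE(g)^{1/2}}{\zeta}\Bigr).
\]
By \eqref{eq:decay}, $\cE(g)$ is negligible. Take $\zeta=e^{-cT}$ with $c>0$ small enough.
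\end{proof}

\subsection{Void probabilities}

The following comparison with a Poisson variable holds for every $z>0$.

\begin{lemma}\label{lem:void}
Let $g\in L^2(\mu)$, $m\ge0$ and $U'\subseteq U\subseteq\T$. Put $p_0=\E_\mu[g^2;X\cap U=\emptyset]$.
\begin{enumerate}[\rm(a)]
\item If $\beta_X(U)\le m$ whenever $g(X)\ne0$, then $p_0\ge e^{-m}\|g\|^2-\Phi(g)$.
\item If $\beta_X(U\setminus U')\ge m$ whenever $g(X)\ne0$ and $X\cap U'=\emptyset$, then $p_0\le e^{-m}\|g\|^2+\Phi(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) take $U'=\emptyset$. Let $\cA_j$ be the event that $\#(X\cap U)=j$ and $X\cap U'=\emptyset$, and put $p_j=\E_\mu[g^2;\cA_j]$. By \eqref{eq:gnz},
\[
(j+1)p_{j+1}=\E_\mu[g^2\beta_X(U\setminus U');\cA_j]+\theta_j,\qquad\text{where }\sum_j|\theta_j|\le\Phi(g).
\]
In case (a), induction gives
\[
p_j\le\frac{m^j}{j!}\,p_0+\sum_{i<j}\frac{m^{j-1-i}}{(j-1-i)!}\,|\theta_i|.
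\]
Summing over $j$ gives $\|g\|^2\le e^m(p_0+\Phi(g))$. In case (b) the reverse inequality holds with the sum subtracted, and we get $\|g\|^2\ge e^m(p_0-\Phi(g))$.
\end{proof}

\begin{lemma}\label{lem:return}
We have $\|\1_{\cG_7\setminus\cG_1}Q_T\|\le\delta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lip}(c), $\cG_7\setminus\cG_1$ is covered by the $n^{O(1)}$ sets
\[
\{X\in\cG_7:\pm(h_X(y)-\rho)\ge0.9\eps\},\qquad y\in\cN.
\]
Let $f$ be a unit vector supported on one of them, and put $g=Q_Tf$. Since $Q_T$ is self-adjoint, it suffices to show that $\|g\|\le\delta$.

By Lemma~\ref{lem:davies}, $g$ has negligible norm on $\{\pm(h_X(y)-\rho)<0.6\eps\}$. By Lemma~\ref{lem:trans}, the same holds with $y$ replaced by any other point of $\cN$. By Lemma~\ref{lem:lip}(c), $g$ is therefore within $\delta$ of its restriction $\tilde g$ to
\[
\{X\in\cG_9:\pm(h_X(v)-\rho)\ge\eps/2\text{ for all }v\in\T\}.
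\]
By \eqref{eq:decay} and \eqref{eq:flux}, $\Phi(\tilde g)\le\delta$. We now estimate in two ways the quantity
\[
A=\frac1V\,\E_\mu[\tilde g^2\beta_X(\T)]=\frac zV\int_\T\E_\mu[\tilde g^2;X\cap B(v)=\emptyset]\,dv.
\]

For the sign $+$, \eqref{eq:avg} gives $A\ge(\rho+\eps/4)\|\tilde g\|^2$. Lemma~\ref{lem:void}(b) applies with $U=B(v)$, $U'=B_r(v)$ and $m=\rho$, because $\beta_X(B_r(v))\le\eps/2$ on $\cU$. It gives $A\le\rho\|\tilde g\|^2+z\Phi(\tilde g)$.

For the sign $-$, \eqref{eq:avg} gives $A\le(\rho-\eps/2)\|\tilde g\|^2$. Lemma~\ref{lem:void}(a) with $U=B(v)$ and $m=\rho$ gives $A\ge\rho\|\tilde g\|^2-z\Phi(\tilde g)$.

In both cases $\|\tilde g\|^2\le4z\Phi(\tilde g)/\eps\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Let $W$ be a $k$-dimensional space of functions supported on $\cG_2$ on which $\cE(f)\le\frac12\|f\|^2$. Take $f\in W$ with $\|f\|=1$. Jensen's inequality for the spectral measure of $H$ gives $\|Q_tf\|^2\ge e^{-2t\cE(f)}\ge e^{-t}$.

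Let $t=cT$ and $f'=\1_{\cG_3^*}Q_tf$. If the absolute constant $c>0$ is small enough, the negligible errors in Theorem~\ref{thm:relax} are at most $e^{-10t}$. Then
\[
\|f'\|^2\ge\tfrac12e^{-t},\qquad\cE(f')\le2e^{-3(t-d)/2}.
\]
Since $d=o(t)$, this gives $\cE(f')\le\delta\|f'\|^2$. By Jensen's inequality again, $\|Q_Tf'\|\ge\frac12\|f'\|$.

Put $f''=\1_{\cG_1^*}Q_Tf'$. By \eqref{eq:loc} and Lemma~\ref{lem:return}, $\|f''-Q_Tf'\|\le\delta\|f'\|$. Hence $f''\ne0$, and \eqref{eq:decay} gives $\cE(f'')\le\delta\|f''\|^2$. The map $f\mapsto f''$ is linear and injective on $W$, so its image shows that $E_k(\cG_1^*)\le\delta$.
\end{proof}

\section{The end of the fluid phase}\label{sec:end}

\subsection{Loss of homogeneity}

Once $z$ passes $d^{(1/2+o(1))d}$, a single small pocket of free volume can carry a large insertion rate. A second moment calculation detects this.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
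Suppose that $\phi(\cA)<z^{-2}$, and let $\nu=\mu(\cdot\mid\cA)$. We have $d\le\rho\le\log z-1$. Put $s=\sqrt d/(\rho+1)$ and $m=\rho+d+3$.

If $|y-y'|\le s$, then homogeneity and \eqref{eq:lens} give $\beta_X(B(y)\cup B(y'))\le m$ on $\cA$. By Lemma~\ref{lem:void}(a), both $y$ and $y'$ are free with $\nu$-probability at least $e^{-m}-z^{-2}\ge e^{-m}/2$. Therefore
\[
\E_\nu\int_{B(0)}\beta_X(B_s(y))\,\beta_X(dy)\ge\tfrac12z^2s^de^{-m}=\tfrac12\rho\,zs^de^{-d-3}.
\]
By homogeneity the left side is at most $2(\rho+2)$. Hence $z^{1/d}s\le e+o(1)$. On the other hand $z^{1/d}\ge2\sqrt d\log d$, so
\[
z^{1/d}s\ge\frac{z^{1/d}}{\sqrt d\,\log(z^{1/d})}\ge4-o(1).
\]
This is a contradiction.
\end{proof}

\subsection{A competing crystal}

We need a lattice packing that is denser than the fluid and has few nearly touching pairs. The \emph{density} of a lattice is its number of points per unit volume. As in Klartag's work~\cite{Kl}, we deform a random lattice by a Gaussian matrix. To keep track of short vectors we do this in a single step, using \v Sid\'ak's inequality in the manner of Gluskin~\cite{Gl}.

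\begin{lemma}\label{lem:lattice}
There is a lattice in $\R^d$ of density at least $d^{5/4}$ whose nonzero vectors satisfy $\sum_v|v|^{-27d}\le d^{-3}$.
\end{lemma}

\begin{proof}
By Siegel's theorem~\cite{Si}, for integrable $f\ge0$ the average of $\sum_{v\ne0}f(v)$ over lattices of density $\alpha$ is $\alpha\int f$. The function $\min\{1,|v|^{-1.05d}\}$ has integral $21$. So some lattice $\Gamma$ of density $1/42$ satisfies
\[
\sum_{v\in\Gamma\setminus\{0\}}e^{-1.05s_v}\le\tfrac12,\qquad\text{where }s_v=d\log|v|.
\]
In particular every $s_v\ge\frac12$.

Let $M$ be a centered Gaussian symmetric matrix, with variance $12d^{-2}\log d$ in every direction for the Frobenius inner product. For $v\in\Gamma\setminus\{0\}$ consider the event
\begin{equation}\label{eq:slab}
|\langle Mv,v\rangle|\le1.9\,|v|^2\log|v|.
\end{equation}
Its probability $\pi_v$ satisfies $1/\pi_v=O(\sqrt{\log d})$ and
\[
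1-\pi_v\le\exp(-0.15s_v^2/\log d)\le d^{1.84}e^{-1.05s_v}.
\]
\v Sid\'ak's inequality~\cite{Sid} says that a centered Gaussian vector lies in an intersection of symmetric slabs with probability at least the product of the individual probabilities. Since $-\log\pi_v\le(1-\pi_v)/\pi_v$, the events \eqref{eq:slab} all hold with probability at least $\exp(-d^{1.9})$.

By Gaussian concentration, $\|M\|_{op}\le0.01$ and $\|M\|_F^2\ge5.6\log d$ outside an event of probability $\exp(-d^{2-o(1)})$. So some $M$ satisfies all these conditions. As
\[
\det(I+M)\det(I-M)\le e^{-\|M\|_F^2},
\]
after changing the sign of $M$ if necessary we have $\det(I+M)\le d^{-2.8}$. The lattice $(I+M)^{1/2}\Gamma$ then has density at least $d^{1.4}/42$.

For $0\le x\le0.01$ we have $1-x\ge e^{-1.01x}$. So by \eqref{eq:slab}, the image $v'$ of $v$ satisfies $|v'|\ge|v|^{0.04}$, and $\sum|v'|^{-27d}\le\frac12$. Finally, dilate the lattice by $d^{1/(9d)}$.
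\end{proof}

\begin{lemma}\label{lem:crystal}
If $L\ge d$ and $z\ge z_1$, then $\log Z(\Omega)\ge d^{9/4}V/8$.
\end{lemma}

\begin{proof}
Some translate of the lattice in Lemma~\ref{lem:lattice} has $N\ge d^{5/4}V(1-2/L)^d\ge d^{5/4}V/8$ points in $[0,L-2]^d$. Displace these points independently and uniformly within balls of radius $s$, where $s^2=\log d/(10^3d)$. The balls are disjoint, and no two spheres can overlap across the boundary of the cube.

Two spheres at lattice separation $v$, with displacements $u$ and $u'$, can overlap only if $\langle u'-u,v/|v|\rangle>|v|-1\ge\log|v|$. A coordinate of $u$ satisfies $\E e^{qu_1}\le e^{q^2s^2/(2d)}$. Taking $q=27d$ bounds the probability of overlap by $d\,|v|^{-27d}$. So if $p_{ij}$ is the probability that spheres $i$ and $j$ overlap, then $\sum_jp_{ij}\le d^{-2}$ for every $i$.

It follows that $p_{ij}\le2p_{ij}\prod(1-2p_{kl})$, where the product is over the pairs that meet $\{i,j\}$. Under this condition the Lov\'asz local lemma~\cite[Lemma~5.1.1]{AS} says that no overlap occurs with probability at least $\prod_{i<j}(1-2p_{ij})\ge e^{-N}$. Hence
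\[
Z(\Omega)\ge(zs^d/e)^N\ge(10^{d/2}/e)^N\ge e^{dN}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
We have $\kappa(z_1)=d^{c_1}$ with $c_1=10^{-14}$. Put $c=c_1/10$. Then \eqref{eq:hyp} holds at $z_1$ for all $L\le\exp(d^c)$. Take $\bar z=z_1$, and let $\cF_z$ be the sets constructed in Section~\ref{sec:new}. Negligible quantities are now $o(\exp(-d^{1+c}))$.

At $z_1$, Theorem~\ref{thm:main}(iii) gives $\log Z(\cF)\le Vd^2\log^2d$. By Lemma~\ref{lem:crystal}, $\mu(\cF)\le e^{-d^2V}$. The function $\log Z(\Omega)$ is convex in $\log z$ and is at most $V$ at $z=1$. So at $z_1$,
\[
\E_\mu\#X\ge\frac{\log Z(\Omega)-V}{\log z_1}\ge d^{6/5}V.
\]
This proves (i).

Next increase $\log z$ in steps of at most $1/(100n)$, from $z=100^{-d}$ to $z=z_1$. In one step the probability of a fixed set changes by a factor of at most $e^{0.01}$. By \eqref{eq:unique}, $\mu(\cF_z)$ changes by a factor of at most $1.02$. It starts at $1$ and ends near $0$, so it lies in $[0.4,0.6]$ at some $z_*$. Since $\cE(\1_\cF)=\cE(\1_{\Omega\setminus\cF})$, both exit rates are negligible there. This proves (ii).

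At both fugacities, the test function $\1_\cF$ shows that the spectral gap is at most $\phi(\cF)/(1-\mu(\cF))$, which is negligible.
\end{proof}

\end{document}
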